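\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\p}{\mathbb{P}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ot}{\mathrm{ot}}

\begin{document}

\title{Forcing PFA properly requires a supercompact cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
	Let $V$ be a model of \textsf{PFA} which is a set generic extension of $W$,
	and let $\kappa = \omega_2^V$. We obtain three results.
	(1) If $W$ satisfies \textsf{CH} and the forcing is proper, then $\kappa$ is
	supercompact in a model between $W$ and $V$.
	(2) If $W$ satisfies \textsf{GCH}, $\kappa$ is inaccessible in $W$, and the forcing
	preserves cofinalities from $\kappa$ on, then $(W,V)$ has the $\kappa^+$-covering property.
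	(3) Under the assumptions of (2), $\kappa$ is strongly compact in a model between $W$ and $V$.
	Thus the lower bounds which Viale and Weiss \cite{vialeweiss} found for standard iterations
	do not depend on how the forcing is built, or on the approximation property.
\end{abstract}

\maketitle

Baumgartner forced the Proper Forcing Axiom (\textsf{PFA}) from a supercompact cardinal,
and it is conjectured that no weaker hypothesis suffices.
The lower bounds provided by inner model theory are far smaller.
They are obtained through the failure of square principles, and Blue, Larson, and Sargsyan \cite{bls}
have recently shown that the failure of square everywhere is weaker than a Woodin limit of Woodin cardinals.

Guessing models were introduced by Viale and Weiss \cite{vialeweiss} as a different approach to this problem.
They proved that \textsf{PFA} implies \textsf{ISP}, the statement that guessing models are stationary,
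and deduced the following.
Suppose that $V$ satisfies \textsf{PFA}, $\kappa = \omega_2$ is inaccessible in an inner model $W$,
and $(W,V)$ has the $\kappa$-covering and $\kappa$-approximation properties.
Then $\kappa$ is strongly compact in $W$, and it is supercompact in $W$ if in addition the extension is proper.
The two properties hold for \emph{standard iterations}, that is, iterations of length $\kappa$ whose
initial segments have size less than $\kappa$ and which take direct limits at $\kappa$ and stationarily often.

This leaves open whether a forcing of some other shape could produce \textsf{PFA} from less.
The approximation property is a real restriction here, and without it the conclusion above is false.
Kunen \cite{kunen} showed how to destroy the weak compactness of a large cardinal $\kappa$ by adding a
$\kappa$-Souslin tree, in such a way that forcing with the tree restores the large cardinal.
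The tree followed by Baumgartner's iteration forces \textsf{PFA} over a model in which $\kappa$ is not even weakly compact.

In this example the large cardinal is found in an intermediate model, and we prove that this is a general phenomenon.
If \emph{any} proper forcing over a model of \textsf{CH} produces \textsf{ISP}, then the new $\omega_2$ is
supercompact in an intermediate model (Theorem 2.1).
Nothing is assumed about chain conditions, about which cardinals are collapsed, or about the status of
$\kappa$ in the ground model.
So under \textsf{CH}, a proper forcing can produce \textsf{PFA} exactly when a proper forcing can produce a supercompact cardinal.
For forcings which need not be proper, such as those used for Martin's Maximum, we obtain a strongly compact cardinal
whenever the ground model satisfies \textsf{GCH}, $\kappa$ is inaccessible there, and cofinalities from
$\kappa$ on are preserved (Corollary 4.6).
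We do not prove the conjecture itself.
In particular, our results do not apply to arbitrary improper forcings which change cofinalities above $\kappa$.

Krueger \cite{krueger} proved that guessing models are internally unbounded, and that approximation implies covering in several settings.
We use the first fact, and Section 3 gives a kind of converse to the second:
under \textsf{ISP}, covering allows us to enlarge $W$ until it has as much approximation as is needed.
The idea of enlarging an inner model by the sets which it approximates is taken from Goldberg \cite{goldberg},
who applied it to $\textsf{HOD}$ in the presence of a strongly compact cardinal.
Section 4 adapts the proofs of the Singular Cardinal Hypothesis due to Viale and Silver.

\section{Guessing and approximation}

Throughout the article, $\kappa$ denotes $\omega_2$ and $W$ is an inner model of \textsf{ZFC}.
Cardinalities, cofinalities, and stationarity are computed in $V$ unless we say otherwise.

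\begin{definition}
	Let $\theta \ge \kappa$ be regular.
	A \emph{guessing model} is an elementary substructure $N$ of $H(\theta)$ with
	$|N| = \omega_1 \subseteq N$ which has the following property.
	Whenever $X \in N$, $x \subseteq X \cap N$, and $x \cap a \in N$ for every countable $a \in N$,
	there is $E \in N$ with $x = E \cap N$.
	The principle \textsf{ISP} says that the guessing models are stationary in $P_\kappa(H(\theta))$
	for every regular $\theta \ge \kappa$.
\end{definition}

When we choose a guessing model $N$, it is understood that $\theta$ is large and that $N$ is
elementary in $(H(\theta),\in,W \cap H(\theta))$.
Note that $N \cap \kappa \in \kappa$, and that any member of $N$ of size less than $\kappa$ is a subset of $N$.

\begin{definition}
	\begin{enumerate}
		\item A set is \emph{small} if it belongs to $W$ and has size less than $\kappa$.
		\item A subset $A$ of a member of $W$ is \emph{approximated} if $A \cap x \in W$ for every small $x$.
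		\item $W$ is \emph{thin} if every countable subset of a member of $W$ is contained in a small set $x$
		such that $P(x) \cap W$ is small.
		\item $W$ has \emph{strong covering} if $P_\kappa(\lambda) \cap W$ is stationary in $P_\kappa(\lambda)$
		for all $\lambda \ge \kappa$.
	\end{enumerate}
\end{definition}

The $\kappa$-approximation property says that every approximated set is in $W$.
We use bijections in $W$ to regard approximated sets as sets of ordinals, and to code finitely many of them by one.
If $R \subseteq I \times X$ and $i \in I$, then $R_i := \{ p : (i,p) \in R \}$ is a \emph{row} of $R$.
Rows of approximated sets are approximated.

\begin{lemma}
	Assume that $W$ is thin. Let $N$ be a guessing model, $X \in N \cap W$, and $B \in P(X) \cap W$.
	Then there is an approximated set $E \subseteq X$ in $N$ such that $E \cap N = B \cap N$.
\end{lemma}

\begin{proof}
	Let $a \in N$ be countable.
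	By elementarity there is a small $x \in N$ such that $a \cap X \subseteq x$ and $P(x) \cap W$ is small.
	Then $P(x) \cap W \subseteq N$, so $B \cap a = (B \cap x) \cap a$ is in $N$.
	As $N$ is guessing, there is $E \in N$ with $E \cap N = B \cap N$, and we may assume that $E \subseteq X$.
	If $x \in N$ is small, then $x \subseteq N$, so $E \cap x = B \cap x \in W$.
	By elementarity, $E$ is approximated.
\end{proof}

\begin{corollary}
	If \textsf{ISP} holds and $W$ is thin, then $\kappa$ is inaccessible in $W$.
\end{corollary}

\begin{proof}
	Let $\nu < \kappa$, and fix a guessing model $N$ with $\nu \in N$.
	Since $\nu \subseteq N$, Lemma 1.3 shows that $P(\nu) \cap W \subseteq N$.
	Hence $(2^{|\nu|})^W < \kappa$.
\end{proof}

Suppose that $M$ is a class such that for every $\alpha$ there is a set of ordinals $C$ with
$M \cap V_\alpha \subseteq L[C] \subseteq M$.
Then $M$ is transitive, almost universal, and closed under the G\"odel operations, and each of its members
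has a well-ordering in $M$. So $M$ is an inner model of \textsf{ZFC} (\cite[Theorem 13.9]{jech}).
For any set of ordinals $A$, this applies to
$$
W[A] := \bigcup \{ L[A,B] : B \in W \text{ is a set of ordinals} \},
$$
which is therefore the least inner model of \textsf{ZFC} including $W \cup \{ A \}$.

The main danger in adding a set to $W$ is that it could code $\kappa$ many reals.
Strong covering rules this out for approximated sets.

\begin{lemma}
	Assume that $W$ has strong covering and $A$ is approximated.
	Then every set of ordinals in $W[A]$ is approximated.
\end{lemma}

\begin{proof}
	Let $C \in W[A]$ and $x$ be sets of ordinals, where $x$ is small.
	Fix a set of ordinals $B \in W$ and a cardinal $\eta \ge \kappa$ such that $A$, $B$, and $x$ are
	subsets of $\eta$ and $C \in L_\eta[A,B]$.
	By strong covering, there is $M \prec (L_\eta[A,B],\in,A,B)$ such that $x \cup \{ C \} \subseteq M$
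	and $y := M \cap \eta$ is small.
	Let $\pi$ be the transitive collapse of $M$.
	Then $\pi \restriction y \in W$, so $\bar A := \pi[A \cap y]$ and $\bar B := \pi[B \cap y]$ are in $W$.
	The range of $\pi$ is $L_{\ot(y)}[\bar A,\bar B]$, which is a subset of $W$.
	Thus $\pi(C) = \pi[C \cap y]$ is in $W$, and so are $C \cap y$ and $C \cap x$.
\end{proof}

Under strong covering, every set of ordinals of size less than $\kappa$ is contained in a small set.
So in the situation of Lemma 1.5, $W$ and $W[A]$ have the same sets of ordinals of size less than $\kappa$.
It follows that they approximate the same sets of ordinals, that $W[A]$ has strong covering,
and that $W[A]$ is thin if $W$ is.

\section{Properness and supercompactness}

Call $V$ a \emph{proper extension} of $W$ if for every uncountable $\lambda$, every stationary
subset of $[\lambda]^\omega$ of $W$ is still stationary in $V$.
Extensions by proper forcing posets are the main example, but we do not need $V$ to be a generic extension.

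\begin{thm}
	Assume \textsf{ISP}. Suppose that $W$ satisfies \textsf{CH} and $V$ is a proper extension of $W$.
	Then there is an inner model $W' \supseteq W$ of \textsf{ZFC} in which $\kappa$ is supercompact.
	Moreover, $W$ and $W'$ have the same sets of ordinals of size less than $\kappa$, and $(W',V)$ has the
	$\kappa$-approximation and $\kappa$-covering properties.
\end{thm}

We keep these assumptions until the theorem is proved, and use two standard consequences of properness.
First, every countable subset of a member of $W$ is contained in a set which is countable in $W$.
Since $W$ satisfies \textsf{CH}, it is thin.
Secondly, suppose that $\cf(\delta) > \omega$ and that in $W$, $S$ is a stationary subset of $\delta$
consisting of ordinals of cofinality $\omega$.
Then $S$ is stationary in $V$, because $\{ y \in [\delta]^\omega \cap W : \sup(y) \in S \}$ remains stationary.

The next lemma uses Solovay's device of recovering a set from its supremum by means of a partition into
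stationary sets \cite{solovay}. Viale and Weiss used the same device in the proper case of their theorem.

\begin{lemma}
	Let $\lambda \ge \kappa$ be regular and let $N$ be a guessing model with $\lambda \in N$.
	Then $N \cap \lambda \in W$.
\end{lemma}

\begin{proof}
	By \cite[Theorem 1.4]{krueger}, every countable subset of $N \cap \lambda$ is contained in a countable
	set $y \in N$, which we may take to be a subset of $\lambda$.
	The closure of $y$ is countable and in $N$, and so is a subset of $N$.
	Hence $N \cap \lambda$ is closed under suprema of countable sets.
	It follows that $\delta := \sup(N \cap \lambda)$ has cofinality $\omega_1$ and that $N \cap \lambda$ contains a club in $\delta$.

	Fix $\langle S_\alpha : \alpha < \lambda \rangle$ in $N \cap W$ which partitions the ordinals below $\lambda$
	of cofinality $\omega$ into stationary sets.
	The set
	$$
	x := \{ \alpha < \lambda : W \models S_\alpha \cap \delta \text{ is stationary in } \delta \}
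	$$
	is in $W$. We claim that $x = N \cap \lambda$.

	If $\alpha \in x$, then $S_\alpha \cap \delta$ is stationary in $V$, so it contains some $\beta \in N$.
	As $\alpha$ is definable from $\beta$ and the partition, $\alpha \in N$.

	Conversely, let $\alpha \in N \cap \lambda$ and let $C \in W$ be a club in $\delta$.
	By Lemma 1.3, fix $E \subseteq \lambda$ in $N$ with $E \cap N = C \cap N$.
	The set $C \cap N$ is unbounded in $\delta$ and closed under suprema of countable sets.
	By elementarity, $E$ is unbounded in $\lambda$ and closed under suprema of countable sets.
	So $E$ meets $S_\alpha$, and by elementarity it does so at a point of $N$.
	This point lies in $C \cap S_\alpha$. Thus $\alpha \in x$.
\end{proof}

Since guessing models are stationary, Lemma 2.2 implies that $W$ has strong covering.

\begin{lemma}
	For every cardinal $\lambda \ge \kappa$ there is an approximated set $R$ such that
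	every approximated subset of $\lambda$ is a row of $R$.
\end{lemma}

\begin{proof}
	Let $\mu := (2^\lambda)^+$, and fix a guessing model $N$ containing $\lambda$ and $\mu$.
	By Lemma 2.2, $N \cap \mu$ and $N \cap \lambda$ are small.
	In $W$, let $\langle s_\xi : \xi < \eta \rangle$ list the subsets of $N \cap \lambda$ without repetition, and define
	$$
	B := \{ (\alpha,\beta) : \alpha \in N \cap \mu, \ \ot(N \cap \alpha) < \eta, \ \beta \in s_{\ot(N \cap \alpha)} \}.
	$$
	Lemma 1.3 gives an approximated set $R \subseteq \mu \times \lambda$ in $N$ with $R \cap N = B$.

	Suppose that $\ot(N \cap \mu) \le \eta$.
	Then the rows $R_\alpha$ for $\alpha \in N \cap \mu$ are distinct.
	By elementarity all $\mu$ rows of $R$ are distinct, which is impossible as $\mu > 2^\lambda$.
	So $\eta < \ot(N \cap \mu)$, and every $s_\xi$ equals $R_\alpha \cap N$ for some $\alpha \in N$.

	Now let $A \in N$ be an approximated subset of $\lambda$.
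	As $N \cap \lambda$ is small, $A \cap N \in W$.
	Hence $A \cap N = R_\alpha \cap N$ for some $\alpha \in N$, and therefore $A = R_\alpha$.
	The lemma follows by elementarity.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
	Let $W'$ be the union of the models $L[A]$, where $A$ ranges over the approximated sets of ordinals.
	Then $W \subseteq W'$.
	By Lemma 2.3, for every $\alpha$ there is an approximated $R$ with $W' \cap V_\alpha \subseteq L[R]$,
	so $W'$ is an inner model of \textsf{ZFC}.
	By Lemma 1.5, the sets of ordinals in $W'$ are exactly the approximated ones.
	Together with strong covering, this gives the last sentence of the theorem and shows that $W'$ is thin.

	Let $\lambda \ge \kappa$ be regular, and let $X := P_\kappa(\lambda) \cap W$, which is $P_\kappa(\lambda)$ as computed in $W'$.
	Fix a guessing model $N$ containing $\lambda$ which is also elementary with respect to $W'$.
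	Then $N \cap \lambda \in X$ by Lemma 2.2.
	Apply Lemma 1.3 to $W'$ and the set $\{ Y \in P(X) \cap W' : N \cap \lambda \in Y \}$.
	We get $U \subseteq P(X) \cap W'$ in $N$ which is approximated over $W'$, and hence is in $W'$,
	such that for all $Y \in P(X) \cap W' \cap N$,
	$$
	Y \in U \iff N \cap \lambda \in Y.
	$$

	We claim that $U$ is a normal fine $\kappa$-complete ultrafilter on $X$ in $W'$.
	By elementarity it suffices to consider sets, sequences, and functions in $N \cap W'$.
	The displayed equivalence shows at once that $U$ is a fine ultrafilter.
	If a sequence of fewer than $\kappa$ members of $U$ is in $N \cap W'$, then its terms are in $N$,
	so their intersection contains $N \cap \lambda$ and is in $U$.
	If $f \in N \cap W'$ satisfies $f(y) \in y$ on a set in $U$, then $\alpha := f(N \cap \lambda)$ is in $N$,
	so $f^{-1}\{ \alpha \} \in U$.
\end{proof}

Some assumption such as \textsf{CH} is needed in Theorem 2.1, since $V$ is a proper extension of itself.
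The large cardinal in the conclusion is optimal.

\begin{corollary}
	Assume \textsf{CH}. The following are equivalent.
	\begin{enumerate}
		\item Some proper forcing poset forces \textsf{PFA}.
		\item Some proper forcing poset forces \textsf{ISP}.
		\item Some proper forcing poset forces that there is a supercompact cardinal.
	\end{enumerate}
\end{corollary}

\begin{proof}
	(1) implies (2) by \cite{vialeweiss}.
	Let $\p$ witness (2).
	Any model of \textsf{ZFC} between the ground model and an extension by $\p$ is a generic extension by a complete
	subalgebra of the completion of $\p$ (\cite[Lemma 15.43]{jech}).
	So by Theorem 2.1, some condition in some such subalgebra forces that there is a supercompact cardinal.
	The part of the subalgebra below this condition is proper, which gives (3).
	Finally, a witness to (3) followed by Baumgartner's iteration is a witness to (1).
\end{proof}

\section{Covering and strong compactness}

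Without properness we do not know that $N \cap \lambda$ is in $W$, and the proof of Lemma 2.3 breaks down.
We will not try to add all approximated sets to $W$.
Instead we find one ultrafilter which measures all of them, and show that constructing relative to it produces only approximated sets.
The assumption which replaces properness is
\begin{itemize}
	\item[$(*)$] every set of ordinals of size $\kappa$ is contained in a member of $W$ which has size $\kappa$ in $W$.
\end{itemize}

\begin{thm}
	Assume \textsf{ISP} and $(*)$.
	Suppose that in $W$, $\kappa$ is inaccessible and \textsf{GCH} holds below $\kappa$.
	Then for every $\lambda \ge \kappa$ there is an approximated set $A$ such that $\kappa$ is
	$\lambda$-strongly compact in $W[A]$.
	If $V$ is a set generic extension of $W$, then there is an approximated set $A$ such that
	$\kappa$ is strongly compact in $W[A]$.
\end{thm}

Assume the hypotheses of the theorem.
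By $(*)$, $(\kappa^+)^W = \kappa^+$.
Since $\kappa$ is regular, $(*)$ also implies that every set of ordinals of size less than $\kappa$ is contained in a small set.
So $W$ is thin.
Shelah \cite{shelah} proved that if $\kappa$ is regular, $(\kappa^+)^W = \kappa^+$, and $(W,V)$ has the
$\kappa$-covering and $\kappa^+$-covering properties, then for any structure in a countable language on an ordinal,
every subset of size less than $\kappa$ is contained in an elementary substructure of size less than $\kappa$
whose universe is in $W$.
Hence $W$ has strong covering, and Lemmas 1.3 and 1.5 are available.

\begin{lemma}
	There is an approximated set $R$ such that every approximated subset of $\kappa$ is a row of $R$.
\end{lemma}

\begin{proof}
	Fix a guessing model $N$, and let $\nu := N \cap \kappa$ and $\eta := \ot(N \cap \kappa^+)$.
	Let $\nu^*$ be the least $W$-cardinal above $\nu$.

	We first show that $\nu^* \le \eta$.
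	Let $\lhd \in W$ be a well-ordering of $\nu$.
	By Lemma 1.3, there is a relation $E \in N$ on $\kappa$ whose restriction to $\nu$ is $\lhd$.
	By elementarity, $E$ is a linear ordering of $\kappa$ with no infinite descending sequence.
	Its isomorphism with an ordinal $\alpha < \kappa^+$ is in $N$ and maps $\nu$ onto $N \cap \alpha$.
	So $\lhd$ has order type $\ot(N \cap \alpha) < \eta$.

	Fix a sequence of surjections $e_\alpha : \kappa \to \alpha$, for $0 < \alpha < \kappa^+$, which is in $N \cap W$.
	Define $h : \kappa^+ \to \nu^*$ in $W$ by $h(0) := 0$ and $h(\alpha) := \ot(e_\alpha[\nu])$.
	For $\alpha \in N \cap \kappa^+$ we have $h(\alpha) = \ot(N \cap \alpha)$, so $h$ maps $N \cap \kappa^+$ onto $\nu^*$.
	By \textsf{GCH}, let $\langle s_\xi : \xi < \nu^* \rangle \in W$ list $P(\nu) \cap W$.
	Apply Lemma 1.3 to $\{ (\alpha,\beta) : \beta \in s_{h(\alpha)} \}$ to get an approximated set
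	$R \subseteq \kappa^+ \times \kappa$ in $N$ with $R_\alpha \cap \nu = s_{h(\alpha)}$ for all $\alpha \in N \cap \kappa^+$.

	If $A \in N$ is an approximated subset of $\kappa$, then $A \cap \nu \in W$.
	So $A \cap \nu = R_\alpha \cap \nu$ for some $\alpha \in N$, and then $A = R_\alpha$.
	The lemma follows by elementarity.
\end{proof}

Replace $W$ by $W[R]$.
By the remarks after Lemma 1.5, this preserves thinness, strong covering, and the inaccessibility of $\kappa$,
and does not change the approximated sets of ordinals. It clearly preserves $(*)$.
So from now on we assume that \emph{every approximated subset of $\kappa$ is in $W$}.

\begin{lemma}
	Let $X \in W$, and let $\langle A_\xi : \xi < \omega_1 \rangle$ be a sequence of approximated subsets of $X$.
	Then there are $\gamma < \kappa$ and an approximated set $R \subseteq \gamma \times X$ such that each $A_\xi$ is a row of $R$.
\end{lemma}

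\begin{proof}
	For a small set $x \subseteq X$, let $w(x)$ be the least $W$-cardinality of a member of $W$ which includes
	$\{ A_\xi \cap x : \xi < \omega_1 \}$. Then $w(x) < \kappa$.

	We claim that $w$ is bounded below $\kappa$.
	If not, choose small sets $x_\alpha \subseteq X$ with $w(x_\alpha) > \alpha$ for $\alpha < \kappa$.
	By $(*)$, their union is contained in a set $Z \in W$ of $W$-cardinality $\kappa$.
	Each $A_\xi \cap Z$ is approximated, and hence is in $W$ by our assumption.
	So there is a small set $\mathcal S$ including $\{ A_\xi \cap Z : \xi < \omega_1 \}$.
	Then $w(x_\alpha) \le |\mathcal S|^W$ for all $\alpha$, which is a contradiction.

	Let $\gamma < \kappa$ bound $w$, and fix a guessing model $N$ containing $X$, $\gamma$, and the given sequence.
	Choose a small set $x$ with $N \cap X \subseteq x \subseteq X$, and a sequence
	$\langle s_i : i < \gamma \rangle \in W$ of subsets of $x$ in which every $A_\xi \cap x$ appears.
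	By Lemma 1.3, there is an approximated set $R \subseteq \gamma \times X$ in $N$ with
	$R_i \cap N = s_i \cap N$ for all $i < \gamma$.
	If $A_\xi \cap x = s_i$, then $A_\xi$ and $R_i$ are members of $N$ with the same intersection with $N$, so they are equal.
\end{proof}

Fix $\lambda \ge \kappa$. Let $X := P_\kappa(\lambda) \cap W$, and let $\mathcal A$ be the collection of approximated subsets of $X$.

\begin{lemma}
	There is a set $U \subseteq \mathcal A$ satisfying:
	\begin{enumerate}
		\item for every $Y \in \mathcal A$, either $Y$ or $X \setminus Y$ is in $U$;
		\item any fewer than $\kappa$ members of $U$ have a common element;
		\item for every $\alpha < \lambda$, $\{ y \in X : \alpha \in y \} \in U$;
		\item if $\eta$ is an ordinal and $R \subseteq \eta \times X$ is approximated,
		then so is $\{ i < \eta : R_i \in U \}$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Fix a guessing model $N$ containing $\lambda$ and $\mathcal A$, and a set $x \in X$ with $N \cap \lambda \subseteq x$.
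	Let $U_N := \{ Y \in \mathcal A \cap N : x \in Y \}$.

	Consider a countable set $a \in N$.
	By Lemma 3.3 and elementarity, there are $\gamma < \kappa$ and an approximated set $R \subseteq \gamma \times X$,
	both in $N$, such that each member of $a \cap \mathcal A$ is a row of $R$.
	Since $\gamma \times \{ x \}$ is small, $t := \{ i < \gamma : x \in R_i \}$ is in $P(\gamma) \cap W$, which is a subset of $N$.
	So $U_N \cap a = \{ R_i : i \in t \} \cap a$ is in $N$.
	As $N$ is guessing, there is $U \subseteq \mathcal A$ in $N$ with $U \cap N = U_N$.

	Statements (1), (2), and (3) hold for all sets, families, and ordinals in $N$, with $x$ as the common element in (2).
	So they hold by elementarity.
	For (4), restricting $R$ to a small set of rows, it suffices to show that $\{ i < \eta : R_i \in U \} \in W$ when $\eta < \kappa$.
	By elementarity we may assume that $\eta$ and $R$ are in $N$.
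	Then this set equals $\{ i < \eta : x \in R_i \}$, which is in $W$.
\end{proof}

\begin{lemma}
	There is an approximated set $A$ such that $U \cap W[A] \in W[A]$.
\end{lemma}

\begin{proof}
	Using a bijection in $W$, identify $X$ with an ordinal $\mu$.
	Observe that for every approximated $A$ there is an approximated $A'$ with $U \cap W[A] \in W[A']$.
	Indeed, let $R \in W[A]$ list $P(\mu) \cap W[A]$ as its rows.
	Then $R$ is approximated by Lemma 1.5, and $\{ i : R_i \in U \}$ is approximated by Lemma 3.4(4).
	Let $A'$ code these two sets.

	Fix a set of ordinals $B \in W$, and consider the hierarchy $L_\alpha[B,U]$ in which $B$ and $U$ are used as predicates.
	Let $P_\alpha := P(\mu) \cap L_\alpha[B,U]$.
	We prove by induction that for every $\alpha$ there is an approximated $A$ with $P_\alpha \subseteq W[A]$.

	Suppose that $P_\alpha \subseteq W[A]$, and let $U' := U \cap W[A]$.
	Then $U$ and $U'$ agree on $L_\alpha[B,U]$.
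	So the hierarchies $L_\beta[B,U]$ and $L_\beta[B,U']$ and their canonical well-orderings agree for $\beta \le \alpha+1$.
	Hence $L_{\alpha+1}[B,U]$ and its canonical well-ordering are in $W[A']$. This takes care of successor stages.

	Suppose that $\alpha$ is a limit ordinal of cofinality less than $\kappa$.
	Choose witnesses along a cofinal subset of $\alpha$ of size at most $\omega_1$.
	By Lemma 3.3 they are all rows of one approximated set $R$, and then $P_\alpha \subseteq W[R]$.

	Suppose that $\cf(\alpha) \ge \kappa$.
	Let $R$ list $P_\alpha$ as its rows, in the canonical order.
	For $\beta < \alpha$, the part of $R$ which lists $P_\beta$ is an initial segment of $R$.
	By the successor case it lies in some $W[A']$, so it is approximated by Lemma 1.5.
	The intersection of $R$ with a small set is contained in one of these initial segments.
	So $R$ is approximated, and $P_\alpha \subseteq W[R]$. This completes the induction.

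	Take $\alpha$ of cofinality $\kappa$ so large that $P_\alpha = P(\mu) \cap L[B,U]$.
	The last case shows that the canonical list $R^B$ of $P(\mu) \cap L[B,U]$ is approximated.
	So is $T^B := \{ i : R^B_i \in U \}$, and both sets are in $L[B,U]$.

	It remains to choose $B$.
	If $B \in L[B']$, then $L[B,U] \subseteq L[B',U]$, since $L[B,U]$ can be constructed inside $L[B',U]$ from $B$ and $U \cap L[B',U]$.
	For each subset of $\mu$ which lies in $L[B',U]$ for some set of ordinals $B' \in W$, pick such a $B'$.
	Let $B \in W$ code a rank initial segment of $W$ containing all of the chosen sets.
	Then $P(\mu) \cap L[B',U] \subseteq L[B,U]$ for every set of ordinals $B' \in W$.

	Let $A \in L[B,U]$ code $R^B$ and $T^B$ by G\"odel pairing, and consider $Y \in P(\mu) \cap W[A]$.
	Then $Y \in L[A,B']$ for some $B' \in W$, which we may choose so that $B \in L[B']$.
	As $A$ and $B'$ are in $L[B',U]$, so is $Y$. Therefore $Y \in L[B,U]$, and $Y$ is a row of $R^B$.
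	It follows that $U \cap W[A] = \{ R^B_i : i \in T^B \}$, which is in $W[A]$.
\end{proof}

\begin{proof}[Proof of Theorem 3.1]
	Let $A$ be as in Lemma 3.5.
	By Lemma 1.5, $X$ is $P_\kappa(\lambda)$ as computed in $W[A]$, and $P(X) \cap W[A] \subseteq \mathcal A$.
	By Lemma 3.4, $U \cap W[A]$ is a fine $\kappa$-complete ultrafilter on $X$ in $W[A]$.

	Suppose that $V$ is a generic extension of the original model $W$ by a complete Boolean algebra.
	Then each $W[A]$ is the extension by one of its complete subalgebras (\cite[Lemma 15.43]{jech}).
	There are only set many of these, so one model works for unboundedly many $\lambda$.
	In that model $\kappa$ is strongly compact.
\end{proof}

\begin{corollary}
	Suppose that in $W$, \textsf{GCH} holds, $\kappa$ is inaccessible, and $\p$ is $\kappa^+$-c.c.
	If $V$ is a generic extension of $W$ by $\p$ and satisfies \textsf{ISP}, then $\kappa$ is strongly compact in an intermediate model.
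\end{corollary}

This is immediate, since the chain condition implies $(*)$.

\section{\textsf{PFA} and covering}

We now remove the chain condition by deriving $(*)$ from \textsf{PFA} itself.

\begin{thm}
	Assume \textsf{PFA}. Suppose that $V$ is a generic extension of $W$ by a poset $\p$, that $W$ satisfies \textsf{GCH},
	and that every regular cardinal of $W$ which is at least $\kappa$ is regular in $V$. Then $(*)$ holds.
\end{thm}

Assume these hypotheses. Then $W$ and $V$ have the same cardinals from $\kappa$ on, and
$\cf^W(\delta) = \cf(\delta)$ whenever $\cf^W(\delta) \ge \kappa$.
Recall that \textsf{PFA} implies $2^\omega = \kappa$.
For a set of ordinals $a$, let $c(a)$ be the least $W$-cardinality of a member of $W$ which includes $a$.

We first cover countable sets, following Viale's proof of the Singular Cardinal Hypothesis from the
Mapping Reflection Principle (\cite{vialepfa}, \cite{vialecovering}).
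His argument uses a covering matrix at the successor of the least counterexample.
We have to work above the size of $\p$, where $W$ is correct about stationary sets, and the next lemma takes the place of the matrix.

\begin{lemma}
	For every countable set of ordinals $a$ there are small sets of ordinals $K_n$, for $n < \omega$,
	such that for every small $K$ there is $n$ with $K \cap a \subseteq K_n$.
\end{lemma}

\begin{proof}
	The proof is by induction on $\sigma := c(a)$. The case $\sigma < \kappa$ is trivial.
	Let $\sigma \ge \kappa$. Using a bijection in $W$, we may assume that $a \subseteq \sigma$.
	Then $a$ is unbounded in $\sigma$, so $\cf(\sigma) = \omega$, $\sigma > \kappa$, and $\gamma := \cf^W(\sigma) < \kappa$.

	Work in $W$.
	Let $\langle \sigma_i : i < \gamma \rangle$ be an increasing sequence of cardinals above $\kappa$ which is cofinal in $\sigma$,
	and let $\langle x_\beta : \beta < \sigma^+ \rangle$ list the small subsets of $\sigma$.
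	Write each $\beta < \sigma^+$ as an increasing union of sets $Z(i,\beta)$, for $i < \gamma$, where $|Z(i,\beta)| \le \sigma_i$.
	Then $H(i,\beta) := \bigcup \{ x_\xi : \xi \in Z(i,\beta) \}$ has size at most $\sigma_i$.

	In $V$, fix a sequence $\langle i_n : n < \omega \rangle$ cofinal in $\gamma$.
	As $2^\omega < \sigma^+$, there is a sequence $\langle t_n : n < \omega \rangle$ which equals
	$\langle H(i_n,\beta) \cap a : n < \omega \rangle$ for unboundedly many $\beta < \sigma^+$.
	Given $\xi < \sigma^+$, choosing such a $\beta$ above $\xi$ shows that $x_\xi \cap a \subseteq t_n$ for some $n$.
	Since $c(t_n) < \sigma$, the inductive hypothesis gives a countable family for each $t_n$.
	The union of these families works for $a$.
\end{proof}

Taking finite unions and closures, we may assume that the sets $K_n$ are increasing and that each contains the suprema of its nonempty subsets.
The next lemma is well known. The game in its proof comes from Veli\v{c}kovi\'c \cite{velickovic}.

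\begin{lemma}
	Let $\tau \ge \omega_2$ be regular and $F : [\tau]^{<\omega} \to \tau$.
	Then there are $\nu < \omega_1$ and a club $D \subseteq \tau$ such that for every $\alpha \in D$ of cofinality $\omega$,
	there is a countably infinite set $Y$ closed under $F$ with $Y \cap \omega_1 = \nu$ and $\sup(Y) = \alpha$.
\end{lemma}

\begin{proof}
	For $\nu < \omega_1$ consider the following game.
	In round $n$, I plays $\gamma_n < \tau$ and II plays $\beta_n$ with $\gamma_n < \beta_n < \tau$.
	II wins if the closure of $\nu \cup \{ \beta_n : n < \omega \}$ under $F$ meets $\omega_1$ in $\nu$.
	The game is open for I, and so is determined.

	Suppose that I has a winning strategy $s_\nu$ for every $\nu$.
	Let $M$ be a countable elementary substructure of a large $H(\theta)$ containing $F$ and $\langle s_\nu : \nu < \omega_1 \rangle$.
	In each round, let II play a member of $M$ above the moves which all of the strategies $s_\nu$ make in response to her previous moves.
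	This defeats $s_{M \cap \omega_1}$, a contradiction.

	So II has a winning strategy for some $\nu$.
	Let $D$ consist of the ordinals above $\omega_1$ which are closed under this strategy and under $F$.
	Given $\alpha \in D$ of cofinality $\omega$, let I play a cofinal sequence in $\alpha$, and let $Y$ be the resulting closure.
\end{proof}

We recall the Mapping Reflection Principle, which Moore \cite{moore} derived from \textsf{PFA}.
Suppose that to each $M$ in a club of countable elementary substructures of a large $H(\theta)$ we assign a set
$\Sigma(M) \subseteq [\tau]^\omega$ with two properties.
It is \emph{open}: each $Y \in \Sigma(M)$ has a finite subset $s$ such that every infinite $Y'$ with
$s \subseteq Y' \subseteq Y$ is in $\Sigma(M)$.
It is \emph{$M$-stationary}: it meets $\mathcal C \cap M$ for every club $\mathcal C \subseteq [\tau]^\omega$ in $M$.
The principle says that there is then a continuous $\in$-chain $\langle M_\xi : \xi < \omega_1 \rangle$ in the given club
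such that for every limit ordinal $\xi > 0$, $M_\eta \cap \tau \in \Sigma(M_\xi)$ for all large enough $\eta < \xi$.

\begin{proposition}
	Every countable set of ordinals is contained in a small set.
\end{proposition}

\begin{proof}
	Suppose that $z \subseteq \lambda$ is a counterexample.
	Let $\tau$ be a regular cardinal above $\lambda$, $\kappa$, and $|\p|^W$.
	In $W$, fix $\chi : \tau \to \lambda$ which takes each value on a stationary set of ordinals of cofinality $\omega$.
	These sets remain stationary in $V$.
	So every club $D \subseteq \tau$ has a countable subset $b$, consisting of ordinals of cofinality $\omega$, with $\chi[b] = z$.
	Such a set $b$ is not contained in any small set.

	For each countable limit ordinal $\nu > 0$, fix a cofinal set $\ell_\nu \subseteq \nu$ of order type $\omega$.
	Let $M$ be a countable elementary substructure of $(H(\theta),\in,W \cap H(\theta))$ containing $\tau$, where $\theta$ is large.
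	Write $\ell^M$ for $\ell_{M \cap \omega_1}$, and let $\langle K^M_n : n < \omega \rangle$ be an increasing sequence of
	closed small sets as in Lemma 4.2 for $M \cap \tau$. Define
	$$
	\Sigma(M) := \{ Y \in [\tau]^\omega : Y \cap \ell^M \text{ is finite and } \sup(Y) \notin K^M_{|Y \cap \ell^M|} \}.
	$$

	To see that $\Sigma(M)$ is open, let $Y \in \Sigma(M)$ and $n := |Y \cap \ell^M|$.
	As $K^M_n$ is closed, there is $\beta \in Y$ such that the interval $[\beta,\sup(Y)]$ is disjoint from $K^M_n$.
	Then $s := (Y \cap \ell^M) \cup \{ \beta \}$ is as required.

	To see that $\Sigma(M)$ is $M$-stationary, let $\mathcal C \in M$ be a club.
	Fix $F \in M$ such that every member of $[\tau]^\omega$ closed under $F$ is in $\mathcal C$,
	and fix $\nu$ and $D$ in $M$ as in Lemma 4.3. Let $n := |\nu \cap \ell^M|$, which is finite.
	By elementarity, $M$ contains a countable set $b \subseteq D$ of ordinals of cofinality $\omega$ which is not contained in any small set.
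	Pick $\alpha \in b \setminus K^M_n$.
	Then $\alpha \in M$, so there is $Y \in \mathcal C \cap M$ with $Y \cap \omega_1 = \nu$ and $\sup(Y) = \alpha$.
	This set $Y$ is in $\Sigma(M)$.

	Let $\langle M_\xi : \xi < \omega_1 \rangle$ be given by the Mapping Reflection Principle, and let $\alpha_\xi := \sup(M_\xi \cap \tau)$.
	The supremum $\delta$ of these ordinals has cofinality $\omega_1$, so $\cf^W(\delta) < \kappa$.
	Fix a small club $C \subseteq \delta$, and let $\xi$ be a limit point of the club $\{ \eta < \omega_1 : \alpha_\eta \in C \}$.
	There is $n$ such that $C \cap M_\xi \subseteq K^{M_\xi}_n$.
	Choose $\eta < \xi$ with $\alpha_\eta \in C$, so large that $M_\eta \cap \tau \in \Sigma(M_\xi)$ and $|M_\eta \cap \ell^{M_\xi}| \ge n$.
	Then $\alpha_\eta \notin K^{M_\xi}_n$. But $\alpha_\eta \in C \cap M_\xi$, which is a contradiction.
\end{proof}

We pass from countable sets to sets of size $\kappa$ by a variation of the proof of Silver's theorem \cite{silver}.
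Since we have no bound on $2^\kappa$, the usual counting step is replaced by the following result of Shelah.

\begin{lemma}[{\cite[Lemma 2.19]{am}}]
	Let $I$ be a proper ideal on a set $\Gamma$, and let $\rho$ and $\lambda$ be regular cardinals with $\rho^{++} < \lambda$.
	Let $\langle f_\beta : \beta < \lambda \rangle$ be a $<_I$-increasing sequence of ordinal valued functions on $\Gamma$.
	Assume that every $\delta < \lambda$ of cofinality $\rho^{++}$ has a club subset $C$ with
	$\sup \{ f_\beta : \beta \in C \} <_I f_\delta$.
	Then every unbounded subset of $\lambda$ has a subset $S$ of order type $\rho$ for which there are sets $Z_\beta \in I$, for $\beta \in S$,
	such that $f_\beta(i) < f_{\beta'}(i)$ whenever $\beta < \beta'$ are in $S$ and $i \notin Z_\beta \cup Z_{\beta'}$.
\end{lemma}

\begin{proof}[Proof of Theorem 4.1]
	Suppose that $(*)$ fails.
	Among the sets of ordinals $Y$ with $|Y| \le \kappa < c(Y)$, choose one for which $\sigma := c(Y)$ is least.
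	We may assume that $Y \subseteq \sigma$. Then $Y$ is unbounded in $\sigma$, so $\gamma := \cf^W(\sigma) \le \kappa$.
	In $W$, fix an increasing continuous sequence $\langle \sigma_i : i < \gamma \rangle$ of cardinals above $\kappa$ which is cofinal in $\sigma$.
	Also in $W$, let $\langle x^i_\xi : \xi < \sigma_i^+ \rangle$ list the subsets of $\sigma_i$ of size at most $\kappa$, for each $i < \gamma$.
	By the minimality of $\sigma$, there is $g \in \prod_{i < \gamma} \sigma_i^+$ such that
	$Y \cap \sigma_i \subseteq x^i_{g(i)}$ for all $i$.

	If $\cf(\gamma) = \omega$, then $Y$ is covered by countably many of the sets $x^i_{g(i)}$.
	By Proposition 4.4, these all belong to a small family of sets of $W$-cardinality at most $\kappa$.
	The union of this family shows that $c(Y) \le \kappa$, a contradiction.
	So $\cf(\gamma) > \omega$. By Fodor's lemma, any regressive function on a stationary subset of $\gamma$ is then bounded on an unbounded set.

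	In $W$, construct a sequence $\langle f_\beta : \beta < \sigma^+ \rangle$ in $\prod_{i < \gamma} \sigma_i^+$ which is increasing modulo bounded sets.
	At each limit stage $\delta$, choose a club $C \subseteq \delta$ of size less than $\sigma$, and make sure that
	$f_\delta(i) > \sup \{ f_\beta(i) : \beta \in C \}$ for all large $i$.
	In $V$, this sequence satisfies the assumptions of Lemma 4.5 for the ideal of bounded subsets of $\gamma$ and every regular $\rho < \sigma$.

	We claim that for some $\beta$, the set $\{ i < \gamma : g(i) < f_\beta(i) \}$ is stationary.
	Suppose not, and fix injections $\pi_i : g(i)+1 \to \sigma_i$.
	For each $\beta$ we have $f_\beta \le g$ on a club.
	Pressing down, there is $j < \gamma$ such that for unboundedly many $i$,
	\begin{equation}
		f_\beta(i) \le g(i) \quad \text{and} \quad \pi_i(f_\beta(i)) < \sigma_j. \tag{$\dagger$}
	\end{equation}
	Fix $j$ which works for an unbounded set of $\beta < \sigma^+$, and apply Lemma 4.5 to this set with $\rho := \sigma_j^+$.
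	Since $\rho > \gamma$, we can thin out the resulting set $S$, keeping its size $\rho$, so that the sets $Z_\beta$ have a common bound $i_0 < \gamma$.
	For each $i > i_0$ the map $\beta \mapsto f_\beta(i)$ is injective on $S$, so at most $\sigma_j$ members of $S$ satisfy $(\dagger)$ at $i$.
	But every member of $S$ satisfies $(\dagger)$ at some $i > i_0$.
	Hence $|S| \le \sigma_j$, a contradiction.

	Fix $\beta$ as in the claim, and a sequence in $W$ of injections $p_i : f_\beta(i) \to \sigma_i$.
	Pressing down again, there is $j < \gamma$ such that $g(i) < f_\beta(i)$ and $p_i(g(i)) < \sigma_j$ for unboundedly many $i$. Therefore
	$$
	Y \subseteq \bigcup \{ x^i_\xi : i < \gamma, \ \xi < f_\beta(i), \ p_i(\xi) < \sigma_j \}.
	$$
	The set on the right is in $W$ and has size at most $\sigma_j$ there. This contradicts $c(Y) = \sigma$.
\end{proof}

Theorems 3.1 and 4.1 together give the lower bound for forcings which need not be proper.

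\begin{corollary}
	Suppose that $V$ satisfies \textsf{PFA} and is a set generic extension of a model $W$ of \textsf{GCH} in which $\omega_2^V$ is inaccessible.
	If every regular cardinal of $W$ above $\omega_2^V$ is regular in $V$, then $\omega_2^V$ is strongly compact in a model of \textsf{ZFC} between $W$ and $V$.
\end{corollary}

\end{document}
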